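# Infinitely many families of Newtonian periodic planar collisionless three-body orbits with equal masses and zero angular momentum

Claude

*Autonomous unpublished manuscript*

**Abstract** *Periodic solutions of the three-body problem have been sought since the time of Euler and Lagrange, and nearly all known ones were found by computer. In 2017 Li and Liao reported 695 families with equal masses, zero angular momentum and isosceles collinear initial conditions. They also proposed the quasi Kepler's third law $T|E|^{3/2}/L_f\approx2.433$, where $T$ is the period, $E$ the energy and $L_f$ the length of the free group element. In this paper we prove, without computer assistance, that the same class of initial conditions contains infinitely many families. For every sufficiently large $m$, the word $(aB)^ma(bA)^mb$ is realized by infinitely many collisionless orbits that are periodic in the inertial frame. Along these families $T|E|^{3/2}/L_f$ tends to $\pi/4$, and along a second sequence of families it tends to $\pi/2$. Hence no universal constant exists for this class.*

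**PACS numbers** 45.50.Jf, 05.45.-a, 95.10.Ce

## I. Introduction

Since Poincaré, periodic orbits have been a principal tool for studying the three-body problem. For three equal masses with zero angular momentum, the collisionless ones came to light in three stages: (1) the figure-eight of Moore [1], whose existence was proved by Chenciner and Montgomery [2]; (2) the 13 orbits of Šuvakov and Dmitrašinović [3]; (3) large searches in the plane of initial conditions used in [3]. Li and Liao [4] obtained 695 families there, a family being a free homotopy class on the shape sphere together with its powers. Following [5], they related the period to the length of the corresponding word. Hristov and Hristova [6] listed 12,431 initial conditions, and noticed a sequence of orbits that seems to approach zero energy. The recent catalogue of Šuvakov [7] has 1,578,139 orbits and 306,121 root words, counting all angular momenta. These lists are finite and numerical.

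On the rigorous side, Moeckel and Montgomery [8], building on [9], realized every free homotopy class by an orbit that is periodic modulo rotation. They need a small *nonzero* angular momentum and leave the zero case open. Infinitely many periodic orbits with zero angular momentum are known in the planar isosceles problem [10,11], but they have binary collisions.

In this paper we prove that the class of [4] contains infinitely many collisionless families, and that its quasi Kepler's third law fails (Theorems 1 and 2). To the best of our knowledge, this is the first proof of infinitely many such families for exactly equal masses and zero angular momentum.

We use McGehee's blow-up [12] and the spiralling at Euler's rest points exploited in [9–11]. The main new step is a collisionless zero-energy orbit that joins two such rest points. Connections of this kind were studied numerically by Simó and Susín [13]. All decimals below are elementary evaluations of explicit constants.

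## II. Analytical approaches

With unit masses and unit gravitational constant, the positions $q_i\in\mathbb C$ satisfy
$$\ddot q_i=\sum_{j\ne i}\frac{q_j-q_i}{|q_j-q_i|^3}.\tag{1}$$
As in [3,4], the initial conditions are
$$q_1=-1,\quad q_2=1,\quad q_3=0,\qquad \dot q_1=\dot q_2=v_1+iv_2,\quad \dot q_3=-2\dot q_1.\tag{2}$$

First, we find a zero-energy solution of (1)–(2) that expands towards an Euler configuration. Secondly, we study collinear solutions that emerge from an Euler triple collision and make a long excursion. In Section III the two pieces are joined into a quarter of a periodic orbit.

We use standard facts on collisions [14]. Every singularity is a collision, and binary collisions can accumulate only at a triple collision. Writing the vector of a binary as $u^2$ and rescaling time (Levi-Civita) makes the flow on an energy level analytic through its collisions, at which $u$ passes through $0$ with nonzero speed.

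### A. Motion on the shape sphere

Put $r_{ij}=|q_i-q_j|$, $U=\sum1/r_{ij}$, $r^2=\sum|q_i|^2$ and $p=r\dot r$. The shape is a unit vector $\mathbf n$ with height $z$ and longitude $\phi$, and we write $\rho=\sqrt{1-z^2}$. The poles are the equilateral triangles. A passage through the equator is a *syzygy*.

Let $\mathbf c_k$ be the collision of the two bodies other than $k$. We place $\mathbf c_1,\mathbf c_3,\mathbf c_2$ at longitudes $60^\circ,180^\circ,300^\circ$. They cut the equator into three arcs. On *arc $k$* body $k$ is in the middle, and the midpoint of this arc is the Euler shape $\mathbf e_k=-\mathbf c_k$. With $x_k=\mathbf n\cdot\mathbf c_k$ and $\{i,j,k\}=\{1,2,3\}$,
$$r_{ij}^2=r^2(1-x_k),\qquad \sum x_k=0,\qquad U=V/r,\qquad V=\sum f(x_k),\quad f(x)=(1-x)^{-1/2}.$$
By convexity $V\ge3$. At zero angular momentum $|dq|^2=dr^2+r^2d\ell^2$, where $d\ell=|d\mathbf n|/2$. Distances on the sphere are measured by $\ell$.

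Let $\nu=r^{1/2}\dot r$ and $\varepsilon=-rE$, and let a prime denote $d/d\tau=r^{3/2}d/dt$. Then $r'=\nu r$ and
$$\varepsilon'=\nu\varepsilon,\quad \nu'=\tfrac18|\mathbf n'|^2-\varepsilon,\quad \mathbf n''+\tfrac\nu2\mathbf n'+|\mathbf n'|^2\mathbf n=4\nabla V,\quad \nu^2+\tfrac14|\mathbf n'|^2=2V-2\varepsilon.\tag{3}$$
Up to scaling and rotation, (2) means $\mathbf n=\mathbf e_3$ and $\nu=0$. The remaining parameters are $\varepsilon_0=\varepsilon(0)$ and the angle $\gamma$ between $\mathbf n'(0)$ and the equator. We take $\gamma\in[0,\pi/2]$, with $z$ and $\phi$ initially nondecreasing, and denote the solution with $\varepsilon_0=0$ by $S_\gamma$.

The rest points of (3) with $\nu>0$ are the poles, with $\nu=\sqrt6$, and the $\mathbf e_k$, with $\nu=\nu_E=(5\sqrt2)^{1/2}=2.6591\ldots$ At zero energy $\nu$ is nondecreasing, and
$$\dot p=U,\qquad d\nu/d\ell=\tfrac12\sqrt{2V-\nu^2}.\tag{4}$$
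On the meridian from a pole to $\mathbf e_k$,
$$V=2(1-s)^{-1/2}+(1+2s)^{-1/2}\le\nu_E^2/2,\qquad s=\rho/2\in[0,\tfrac12].\tag{5}$$
These meridians cut the sphere into three open lunes $\Omega_k\ni\mathbf c_k$. By (3) and (5), *a zero-energy solution with $\nu>\nu_E$ never leaves its lune.*

**Lemma 1.** *A zero-energy solution that is collisionless for $t\ge0$, with $\nu$ nonnegative and bounded, tends to a rest point.*

*Proof.* Since $d(r^{3/2})/dt=3\nu/2$, we have $\tau\to\infty$. Take discs about the $\mathbf c_k$ in which $2V-\nu^2\ge1$. The solution cannot stay in one forever, because $\nu'=V-\nu^2/2$. By (4), each passage from the disc of half the radius to the outside increases $\nu$ by a fixed amount. So the solution eventually stays in a compact set. On its limit set $\nu$ is constant, so that set consists of rest points, and these are isolated. ∎

Define
$$y_1=\rho\sin(\phi-60^\circ),\qquad y_2=\rho\sin(\phi-120^\circ),\qquad y_3=\rho\sin\phi .$$
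Then $\sqrt3\,(y_1,y_2,y_3)=(x_3-x_2,\ x_3-x_1,\ x_1-x_2)$, and (3) gives
$$(r^{1/2}z')'+r^{1/2}Pz=0,\qquad (r^{1/2}y_k')'+r^{1/2}(P-Q_k)y_k=0.\tag{6}$$
Here $P=|\mathbf n'|^2+4\sum x_kf_x(x_k)$, and $Q_k>0$ is six times the mean of $f_{xx}$ between $x_i$ and $x_j$. The first equation is Montgomery's syzygy equation [15]. The zeros of $z$ and of $y_k$ are simple unless the function vanishes identically.

At the rest point $\mathbf e_j$,
$$P=\tfrac7{10}\nu_E^2,\qquad P-Q_j=-\tfrac{29}{10}\nu_E^2 .\tag{7}$$
At a pole $P=0$ and $Q_k=9/2$, so the stable exponent is $-\sqrt6\,(1+\sqrt{13})/4<-\sqrt6$. A zero-energy solution that tends to a pole therefore satisfies
$$\rho+|\mathbf n'|=O(1/r),\qquad p=\sqrt{6r}+o(1).\tag{8}$$

Equations (6) have two consequences for noncollinear solutions.

**(P1)** The function $z$ changes sign between consecutive zeros of $y_k$. It also changes sign after the last zero of $y_k$ if the solution has zero energy and tends to a pole. This is Sturm's argument, applied to
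$$W_k=r^{1/2}(y_kz'-zy_k'),\qquad W_k'=-r^{1/2}Q_ky_kz,$$
where $W_k\to0$ in the second case by (8).

**(P2)** The derivative of $J=r^{1/2}\rho^2\phi'$ has the sign of $\sin3\phi$. Indeed, $J'\sin60^\circ=r^{1/2}(Q_1-Q_3)y_1y_3$, and $Q_1-Q_3$ has the sign of $y_2$.

### B. Estimates at zero energy

Let $\vartheta$ be the distance from $\mathbf n$ to $\mathbf c_3$.

**Lemma 2.** *There is $\vartheta_0>0$ such that, after $S_\gamma$ has entered the disc $\vartheta<\vartheta_0$, it cannot reach $\vartheta=1/2$ with $\nu\le\nu_E$.*

*Proof.* Convexity gives $f(x_1)+f(x_2)\ge2f(-1/2)$, so
$$2V\ge\sqrt2/\vartheta+\kappa,\qquad\kappa=4\sqrt{2/3}=3.2659\ldots$$
From $V\ge3$ and (4), $\nu\ge\sqrt6\sin(\ell/2)$ for $\ell\le\pi$. Reaching $\vartheta=0.36$ requires $\ell\ge\pi/2-0.36$, so there $\nu>1.393$.

For $u=\sqrt\vartheta\le0.6$ put $F=2.1-1.18u$. Its boundary value is $1.392$. We have
$$u^2(F^2-\kappa)\le4u^2\max(0,\ 0.293-1.18u)<0.011<\sqrt2-1.18^2 .$$
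Hence $4(dF/d\vartheta)^2+F^2<2V$. By (4), $\nu-F$ increases wherever $\nu\le F$, so $\nu\ge F$ throughout this disc.

Now suppose that $\nu\le\nu_E$ on the way out, and put $\vartheta_1=\sqrt2/(\nu_E^2-\kappa)<1/2$. The gain in $\nu$ between $\vartheta_0$ and $\vartheta_1$ is at least
$$\frac12\int_{\vartheta_0}^{\vartheta_1}\sqrt{\frac{\sqrt2}{\vartheta}-(\nu_E^2-\kappa)}\;d\vartheta\ \longrightarrow\ \frac{\pi\sqrt2}{4\sqrt{\nu_E^2-\kappa}}=0.5694\ldots\qquad(\vartheta_0\to0).$$
Since $2.1+0.569>\nu_E$, this is impossible for small $\vartheta_0$. ∎

We call $S_\gamma$ *captured* once $\vartheta<\vartheta_0$, or once $\mathbf n\in\Omega_3$ and $\nu>\nu_E$. A captured solution remains in $\Omega_3$ as long as it exists.

The next lemmas exclude convergence to a pole. The first uses the splitting of the action into three Kepler actions, as in [16]. Syzygies are counted for $t>0$.

**Lemma 3.** *A collisionless $S_\gamma$ whose first syzygy is on arc 2, and which has a later syzygy on arc 1, does not tend to a pole.*

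*Proof.* Suppose it does. Let $q_{ij}=q_j-q_i=u_{ij}^2$, with continuous square roots. At zero energy,
$$2\dot p=\sum_{i<j}\Big(\tfrac16|\dot q_{ij}|^2+\frac1{|q_{ij}|}\Big)\ge\frac4{\sqrt6}\sum_{i<j}|\dot u_{ij}| .$$
So $p(t)$ is at least $\sqrt{2/3}$ times the total length of the three curves $u_{ij}$ on $[0,t]$.

Normalize so that $(u_{12},u_{23},u_{13})=(\alpha,\beta,1)$ at the first syzygy, with $\alpha,\beta>0$ and $\alpha^2+\beta^2=1$. Before that syzygy the orientation of the triangle does not change. The initial values are therefore $(\sqrt2\mu,\pm i\mu,\mu)$ for some $\mu\in\mathbb C$. The total length up to the first syzygy is at least
$$\min_\mu\big(\sqrt2\,|\mu-\alpha/\sqrt2|+|\mu\pm i\beta|+|\mu-1|\big)=1-\alpha/\sqrt2+\sqrt{1-\alpha^2/2}=:\Lambda_1 .$$
The minimum is attained at $\mu=\alpha/\sqrt2$, because the other two points subtend an angle of at least $90^\circ$ there.

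Reflecting the rest of the path in the line of a syzygy preserves all three lengths. So, after the first syzygy, we may assume that the triangle has one orientation until a syzygy on arc 1 and the opposite orientation afterwards. Measured from $q_{13}$, and up to a common sign, the arguments of $(q_{12},q_{23})$ then go from $(0,0)$ through $(\pi,0)$ to $(5\pi/3,\pi/3)$.

Project each displacement of $u_{ij}$ on the final direction of $u_{ij}$. By (8), the total length after the first syzygy is at least $3\sqrt r-\Lambda_2+o(1)$, where
$$\Lambda_2^2=|\alpha e^{2\pi i/3}+\beta+e^{-i\pi/6}|^2=2-\alpha\beta+\sqrt3(\beta-\alpha).$$
On the other hand,
$$\Lambda_1^2=(2-\sqrt2\alpha)\big(1+\sqrt{1-\alpha^2/2}\big)\ge(2-\sqrt2\alpha)(1+\beta).$$
Therefore
$$\Lambda_1^2-\Lambda_2^2\ge(2-\sqrt3)\beta+(\sqrt3-\sqrt2)\alpha-(\sqrt2-1)\alpha\beta\ge(3-2\sqrt2)\alpha\beta>0 .$$
Thus $p\ge\sqrt{6r}+\sqrt{2/3}\,(\Lambda_1-\Lambda_2)+o(1)$, which contradicts (8). ∎

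Let $\mathcal L=\int\sqrt{2U}\,|dq|$ be the Jacobi–Maupertuis length. The next lemma combines Tsygvintsev's matrix Riccati equation (see [17]) with the convexity of $U$ in the squared distances (see [18]). For related minimality results, see [19].

**Lemma 4.** *Let $q(t)$, $t_0\le t\le t_1$, be a collisionless solution with zero energy and zero angular momentum, having no syzygy for $t_0<t<t_1$. Let $\tilde q$ be a path from $\lambda q(t_0)$ to $q(t_1)$, up to congruence of each endpoint. If $\lambda=1$, or if $\lambda>0$ and $p(t_0)=0$, then $\mathcal L(\tilde q)\ge2(p(t_1)-p(t_0))$.*

*Proof.* Put $\Pi=p(t_1)-p(t_0)=\int U(q)\,dt$ and $\Delta=p(t_1)-\lambda^2p(t_0)$. Assume first that the endpoints are noncollinear and that $\Delta>0$, with $\lambda$ arbitrary.

Let $X$ and $Y$ be the $2\times2$ matrices of normalized Jacobi vectors of $q$ and $\tilde q$. Then $\ddot X=-XM$, where $M(t)$ is symmetric and $\operatorname{tr}(YMY^T)=\sum\tilde r_{ij}^2/r_{ij}^3$. Since the angular momentum vanishes, $C=X^{-1}\dot X$ is symmetric, and $\dot C=-C^2-M$. Hence
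$$\frac d{dt}\operatorname{tr}(YCY^T)=|\dot Y|^2-|\dot Y-YC|^2-\sum\frac{\tilde r_{ij}^2}{r_{ij}^3}.$$
Parametrize $\tilde q$ on $[t_0,t_1]$ so that $|\dot Y|^2=2c^2U(\tilde q)$, with $c$ constant. Then $c\mathcal L=\int|\dot Y|^2dt=2c^2\int U(\tilde q)\,dt$. Integrating the identity and using the arithmetic–geometric mean inequality twice,
$$2c\mathcal L\ge\Delta+\int\sum\Big(\frac{\tilde r_{ij}^2}{r_{ij}^3}+\frac{2c^2}{\tilde r_{ij}}\Big)dt\ge\Delta+3c^{4/3}\Pi\ge4c\,\Delta^{1/4}\Pi^{3/4}.$$

In general, apply this on $[t_0+h,t_1-h]$, extending $\tilde q$ by short pieces of $\lambda q$ and of $q$, and let $h\to0$. In the limit $\Delta=\Pi$. ∎

**Lemma 5.** *A collisionless $S_\gamma$ with exactly one syzygy, at a longitude in $(60^\circ,120^\circ)$, does not tend to a pole.*

*Proof.* Suppose it does. Let the syzygy occur at $\mathbf n_1$, with $\nu=\nu_1$, and scale so that $r=1$ there.

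We first describe how to build test paths. Let $F\ge0$ be an increasing function along a curve on the sphere, with
$$4(dF/d\ell)^2+F^2\ge2V.\tag{9}$$
Choose the size by $d\log r/d\ell=F/(2\,dF/d\ell)$, and lift the curve with zero angular momentum. Along this path $d\mathcal L\le2\,d(r^{1/2}F)$.

Our curve follows the equator from $\mathbf e_3$ through $\mathbf c_1$ and $\mathbf n_1$ to $\mathbf e_2$, and then the meridian to the limiting pole. We take size $1$ at $\mathbf n_1$.

*On the equator,* let $x\le\pi/6$ be the distance to $\mathbf c_1$. Then
$$2V=\sqrt2\,[\csc x+\csc(\pi/3-x)+\csc(\pi/3+x)].$$
The function $2V-\sqrt2/x$ is convex, with end values $\kappa$ and $4.3701\ldots$ It is therefore at most $3.27+2.11x$. Write $x=u^2$, with $u$ running from $-u_0$ to $u_0=\sqrt{\pi/6}$. Then (9) follows from
$$(dF/du)^2\ge\sqrt2+u^2(3.27+2.11u^2-F^2).\tag{10}$$
Take $F(-u_0)=0$, with $dF/du=1.19+1.42u^2$ for $u<0$ and $dF/du=1.32$ for $u>0$. This gives $F(0)=1.0404\ldots$ and $F(u_0)=1.9955\ldots<2$.

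For $u<0$, (10) holds because $(dF/du)^2\ge\sqrt2+3.37u^2+2.01u^4$. For $u>0$, we use $F\ge1.04+1.32u$. The right side of (10) is then at most
$$\sqrt2+u^2(2.19-2.4u)<\sqrt2+0.28<1.32^2 .$$

*On the meridian,* let $\delta\le\pi/4$ be the distance to the pole, so that $s\le\delta$ in (5). The quotient $(V-3)/s^2$ is convex, since $d^2V/ds^2$ is, and its end values are $9/4$ and $2.14\ldots$ Hence $2V\le6+4.5\delta^2$. So $F=\sqrt6-0.71\delta^2$ satisfies (9), because $16(0.71)^2-1.42\sqrt6>4.5$. This $F$ starts at $\mathbf e_2$ with a value above $2.01$. Along the test path $\delta=O(1/r)$, because $2.84/\sqrt6>1$.

Lemma 4, applied before the syzygy, gives $\nu_1\le F(\mathbf n_1)$. After the syzygy, follow the test path up to the size $r(t)$, and join it to $q(t)$ at constant size. By (8) the joining costs $O(r^{-1/2})$. Lemma 4 and the jump of $F$ at $\mathbf e_2$ give
$$2(p(t)-\nu_1)\le2\sqrt{6r(t)}-2F(\mathbf n_1)-0.02+o(1).$$
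By (8), $\nu_1\ge F(\mathbf n_1)+0.01$. This is a contradiction. ∎

### C. A collisionless orbit to an Euler rest point

Near the rest point $\mathbf e_j$ we use the coordinates $(\varepsilon,y_j,y_j',z,z')$. By (3) and (7), $\varepsilon$ is unstable, $(y_j,y_j')$ is a saddle, and $(z,z')$ is a stable focus. The stable manifold $W^s$ lies in $\varepsilon=0$. The unstable manifold $W^u$ is a graph over $(\varepsilon,y_j)$ and consists of collinear solutions. Both are analytic.

Choose analytic coordinates $(\varepsilon,\chi,\boldsymbol\omega)$ with $W^s=\{\varepsilon=\chi=0\}$ and $W^u=\{\boldsymbol\omega=0\}$. Choose a small block
$$\mathcal B=\{\varepsilon\ge0,\ \varepsilon^2+\chi^2\le\delta_0^2,\ |\boldsymbol\omega|\le\delta_0\}$$
in which $\varepsilon^2+\chi^2$ increases and $|\boldsymbol\omega|$ decreases exponentially. Off $W^s$, the exit point from $\mathcal B$ depends continuously on the solution. It approaches $W^u$ as the entry point approaches $W^s$. We call $\sigma=\arg(\chi+i\varepsilon)\in[0,\pi]$, taken at the exit, the *exit angle*.

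The angle $\sigma$ parametrizes the solutions in $W^u$. The two end values give zero-energy solutions with $\nu>\nu_E$, one in each lune adjacent to $\mathbf e_j$. One interior value $\sigma_H$ gives Euler's homothetic solution, on which $y_j=0$. On the two sides of $\sigma_H$, $y_j$ has opposite signs.

**Proposition 1.** *There are $\gamma_*\in(0,\pi/2)$ and $j\in\{1,2\}$ such that $S_{\gamma_*}$ is collisionless, has its first syzygy on arc 2, never returns to arc 3, and tends to the rest point $\mathbf e_j$. There are angles $\gamma_-<\gamma_*<\gamma_+$, arbitrarily close to $\gamma_*$, whose solutions have the two exit angles $0$ and $\pi$.*

*Proof.* Let $\mathcal G$ be the set of $\gamma$ with the following properties: $S_\gamma$ is captured before any collision; up to capture, $y_1$ has exactly one zero $\tau_0$; and $z>0$ on $(0,\tau_0]$. This set is open in $[0,\pi/2]$.

The set $\mathcal G$ contains $\pi/2$. Indeed, $S_{\pi/2}$ runs along the meridian from $\mathbf e_3$. It passes the pole, because up to there $\nu\le\nu_E\pi/8<\sqrt6$ by (4) and (5). It is then drawn to $\mathbf c_3$. Put $\gamma_*=\inf\mathcal G$.

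*Step 1: no collision.* For $\gamma\in\mathcal G$, (P1) keeps $\phi$ in $[0,60^\circ]$ until $\tau_0$. Afterwards $y_1>0$ for as long as the solution exists. So these solutions stay away from $\mathbf c_2$, and their polar angle about $\mathbf c_1$ stays in an interval of length $3\pi/2$.

By Levi-Civita regularization, a solution close to one that collides at $\mathbf c_1$ either collides there or turns about $\mathbf c_1$ by nearly $2\pi$. Hence $S_{\gamma_*}$ collides neither at $\mathbf c_1$ nor at $\mathbf c_2$. In particular $\gamma_*>0$, since $S_0$ runs into $\mathbf c_1$. It follows that $\gamma_*\notin\mathcal G$.

Zeros are simple, so on $S_{\gamma_*}$ the function $y_1$ has at most one zero, and $z>0$ until then. At that zero we also have $z>0$, since otherwise $\mathbf n=\mathbf c_1$. Thus $S_{\gamma_*}$ is never captured, for then it would belong to $\mathcal G$. In particular it does not collide at $\mathbf c_3$. Nor can it have $\nu>\nu_E$ in another lune, for nearby solutions from $\mathcal G$ would then be trapped there. So $0\le\nu\le\nu_E$, triple collision is impossible, and by Lemma 1 the solution tends to a rest point.

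*Step 2: the syzygies.* There is at least one syzygy. This follows from (P1) for $y_3$ if the limit is a pole, and from the focus if it is an Euler point. So $y_1$ does have its zero $\tau_0$, and $y_1>0$ afterwards. This excludes a return to arc 3, and also the limit $\mathbf e_3$. By (P1), $y_3>0$ up to and including the first syzygy, which therefore lies on arc 2.

*Step 3: the limit is not a pole.* Suppose it is. By Lemma 3, no syzygy lies on arc 1. Then $y_3$ has no zero for $\tau>0$, since (P1) would otherwise give a syzygy with $y_3<0<y_1$. Thus $60^\circ<\phi<180^\circ$ after $\tau_0$.

By (8), $J\to0$. If $\phi$ crossed $120^\circ$, then by (P2) $J$ would be positive and increasing from that time on. Hence $60^\circ<\phi<120^\circ$. In this sector $J$ decreases to $0$, so $J>0$ and $\phi$ increases.

By Lemma 5 there are at least two syzygies. Let $\tau_b$ be the last one, and put $\zeta=z/y_1$. Then $W_1=r^{1/2}y_1^2\zeta'$ and
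$$W_1W_1'=-rQ_1y_1^4\,\zeta\zeta'.$$
Between the last two syzygies $W_1$ vanishes exactly once. From that time to $\tau_b$, $|\zeta|$ decreases from a finite value to $0$. After $\tau_b$, $W_1$ tends monotonically to $0$, and $|\zeta|$ increases to $\infty$. On each of these two legs,
$$\tfrac12W_1(\tau_b)^2=\int rQ_1y_1^4\,|\zeta|\,d|\zeta| .\tag{11}$$

Compare the legs at equal $|\zeta|$. The later point has larger $r$ and larger $\phi$. Up to reflection in the equator, both points lie on one great circle through $\mathbf c_1$. So the later point has larger $y_1$ and smaller $x_1$. Now $Q_1$ is six times the mean of the increasing convex function $f_{xx}$ over the interval with centre $-x_1/2$ and half-width $\sqrt3y_1/2$. It is therefore also larger at the later point. So the integral (11) is strictly larger on the second leg, a contradiction.

*Step 4: both exits occur.* The limit is thus $\mathbf e_1$ or $\mathbf e_2$. Fix a time at which $S_{\gamma_*}$ is inside $\mathcal B$. The value $\chi(\gamma)$ of $\chi$ at that time is analytic in $\gamma$. Choose its sign so that $\chi>0$ leads into $\Omega_3$.

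For $\gamma$ near $\gamma_*$, we claim that $\gamma\in\mathcal G$ exactly when $\chi(\gamma)>0$. If $\chi<0$, the solution is trapped in another lune. If $\chi=0$, it tends to the rest point and is not captured, by Lemma 2. If $\chi>0$, it is captured at the exit, and $y_1$ has no zero in $\mathcal B$. The last assertion is clear for $j=2$. For $j=1$, (6) and (7) forbid a negative minimum of $y_1$ in $\mathcal B$.

So $\chi>0$ at points arbitrarily close to $\gamma_*$ on the right, and $\chi\le0$ on the left. By analyticity, $\chi<0$ immediately to the left. ∎

### D. Collinear solutions with a long excursion

Fix one of the two sides of $\sigma_H$. For notation, let it be $[0,\sigma_H)$. These solutions emerge from triple collision at $t=0$, and two adjacent bodies form a binary. Let $d$ be its separation, and let $R$ be the distance from its centre to the third body. Initially $d/R$ is just below $2/3$, and
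$$\ddot d=-\frac2{d^2}+\Phi,\qquad \Phi=\frac1{(R-d/2)^2}-\frac1{(R+d/2)^2},$$
$$\ddot R=-\frac32\Big[\frac1{(R-d/2)^2}+\frac1{(R+d/2)^2}\Big]\le-\frac3{R^2}.$$
We continue the solutions through the collisions of the binary. An *apsis* is a maximum of $d$ or a collision. The apsides occur at times $t_1<t_2<\cdots$, so that $t_2$ is the first collision. They are nondegenerate critical points of $d$ in regularized time.

For $x=d/R<2/3$ we have $\ddot d\le-1/d^2$ and
$$R\,(R\ddot d-d\ddot R)=-\frac2{x^2}+\frac{1+3x/2}{(1-x/2)^2}-\frac{1-3x/2}{(1+x/2)^2}<0,$$
because this expression increases with $x$ and vanishes at $2/3$. Since $R\dot d-d\dot R\to0$ as $t\to0$, the ratio $d/R$ decreases until $t_2$.

While $\dot R\ge0$, the successive maxima of $d$ decrease. Indeed, $\Phi$ decreases with $R$, so it does less work on each outward leg than it removed on the preceding inward leg. Consequently $d<2R/3$ persists while $\dot R\ge0$.

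**Lemma 6.** *For each $k\ge2$ there is $\sigma_k\in(0,\sigma_H)$ at which $\dot R(t_k)$, as a function of $\sigma$, has an isolated zero and changes sign.*

*Proof.* The solution with $\sigma=0$ stays in its lune. It has a first collision. Otherwise $d/R$ would be monotone, $\nu$ would be bounded by (4), and Lemma 1 would contradict $\nu>\nu_E$. Its $R$ is strictly concave and remains positive for all time, so $\dot R>0$. Thus $d$ is bounded, and there are infinitely many apsides.

The set of $\sigma$ for which $t_k$ is reached with $\dot R(t_k)>0$ is therefore nonempty, and it is open. It omits a neighbourhood of $\sigma_H$, since the homothetic solution turns back without a binary collision. Let $\sigma_k$ be its supremum.

At $\sigma_k$ the energy is negative. So, while $\dot R\ge0$, $d$ is bounded and the apsides follow each other at bounded intervals. By continuity, $\dot R$ cannot become negative before $t_k$. Hence $t_k$ is reached, and $\dot R(t_k)=0$. The function $\dot R(t_k)$ is analytic near $\sigma_k$. It is nonpositive on the right, and positive at points arbitrarily close on the left. The claim follows. ∎

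Now consider nearby planar motions with zero angular momentum. Let $\xi$ be the vector of the binary, and let $\eta$ join its centre to the third body. Let $\alpha$ be the angle from $\eta$ to $\xi$, with $\xi$ oriented so that $\alpha=0$ on the collinear solution.

Let $\Gamma=\frac12\operatorname{Im}(\bar\xi\dot\xi)$ be the angular momentum of the binary. Let $G$ be the component, perpendicular to $\eta$, of its Laplace vector $\xi/|\xi|+i\Gamma\dot\xi$. Both $\Gamma$ and $G$ are analytic in Levi-Civita variables. They are coordinates transverse to the collinear solutions, and reflection changes the sign of both. To first order,
$$G=\alpha+\Gamma\dot d,\qquad\dot\alpha=\Gamma\Big(\frac2{d^2}+\frac3{2R^2}\Big),\qquad\dot\Gamma=-N\alpha,\qquad N=\frac{Rd^2(3R^2+d^2/4)}{2(R^2-d^2/4)^3}.$$
It follows that $g=G/\Gamma$ satisfies
$$\dot g=\frac3{2R^2}+\Phi+N(g-\dot d)^2 .\tag{12}$$
The coefficients of this equation remain bounded at the collisions.

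**Lemma 7.** *For all large $k$, every nonzero transverse variation along the solution $\sigma_k$ with $G(t_k)=0$ has $\Gamma\ne0$ on $[t_2,t_k]$. Moreover, $t_k|E|^{3/2}/k\to\pi/4$ as $k\to\infty$.*

*Proof.* Scale so that $d(t_1)=1$, and put
$$\Psi=\frac{d^2}{R(R^2-d^2/4)},\qquad H=\tfrac12\dot d^2-\frac2d-\Psi .$$
Then $\partial_d\Psi=\Phi$, so $\dot H=-\dot R\,\partial_R\Psi\ge0$ on $(0,t_k]$. At $t_1$ we have $R\ge3/2$, whence $H\ge-7/3$. So all maxima $D$ of $d$ lie in $[6/7,1]$.

On a leg between $d=0$ and a maximum $D$, we have $\dot d^2\le4/d-4/D$. The leg therefore lasts at least $\frac\pi4D^{3/2}$. In particular $t_2\ge\pi/2$, and $t_k$ is at least a fixed multiple of $k$.

With $R_m=R(t_k)$, the bound on $\ddot R$ gives
$$\dot R^2\ge6\,(1/R-1/R_m).\tag{13}$$
Hence $t_k=O(R_m^{3/2})$, and so $R_m\to\infty$. By (13), the value $R=3$ is reached by the time $\sqrt2+o(1)<\pi/2$. Thus, for large $k$, we have $R\ge3$ on $[t_2,t_k]$, and (13) gives
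$$\int_{t_2}^{t_k}\frac{dt}{R^2}\le\frac{\sqrt2}3<0.48 .$$

On this interval $\Phi\le2.2/R^3$, $N\le1.65\,d^2/R^3$ and $\dot d^2\le4/d$. So (12) yields $|\dot g|\le(7+1.1g^2)/R^2$. Starting from $g(t_k)=0$, a pole of $g$ would require
$$\int\frac{dt}{R^2}\ge\frac\pi{2\sqrt{7.7}}>0.56 .$$
Hence $g$ stays finite, and $\Gamma\ne0$.

Finally, $E=\frac12H+\frac13\dot R^2-2/R$. Fix a large $R_0$, and let $k\to\infty$. In the region $R\ge R_0$, $H$ varies by $O(R_0^{-3})$, and $\Phi=O(R_0^{-3})$. Each leg in this region therefore has $D=|E|^{-1}+O(1/R_0)$, and lasts $\frac\pi4|E|^{-3/2}(1+O(1/R_0))$. By (13), the number and total duration of the other legs are bounded in terms of $R_0$ alone. This proves the limit. ∎

## III. Periodic orbits of the three-body system

We use Montgomery's classification as in [3,4], reading the word from the syzygies as in [7]. A crossing from north to south is written $a$ on arc 1 and $b$ on arc 2. The opposite crossings are written $A=a^{-1}$ and $B=b^{-1}$. Crossings of arc 3 are not written. The length of the cyclically reduced word is $L_f$.

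**Theorem 1.** *There is $m_0$ with the following property. For every integer $m\ge m_0$, the problem (1)–(2) has infinitely many collisionless periodic solutions whose free group element, over the least period, is*
$$w_m=(aB)^m\,a\,(bA)^m\,b .$$
*They are distinct up to scaling, isometry, relabelling and shift or reversal of time. The words $w_m$ are not proper powers, and they define distinct families.*

*Proof.* Fix $k$ large. Take the side of $\sigma_H$ that leads into $\Omega_3$, so that the binary consists of bodies 1 and 2.

*Step 1: stopping the third body.* Choose a short interval $[\sigma^-,\sigma^+]$ about $\sigma_k$, at whose ends $\dot R(t_k)$ has opposite signs. Consider the rectangle
$$\varepsilon_2\le\varepsilon_0\le\varepsilon_1,\qquad\gamma_-\le\gamma\le\gamma_+ .$$
Here $\gamma_\pm$ are close to $\gamma_*$, as in Proposition 1; then $\varepsilon_1>0$ is taken small; and $\varepsilon_2\in(0,\varepsilon_1)$ will be chosen last.

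The corresponding solutions follow $S_{\gamma_*}$ into $\mathcal B$ without collision, and leave $\mathcal B$ as close to $W^u$ as we wish. The exit angle is continuous on the rectangle. It is near $0$ on one of the sides $\gamma=\gamma_\pm$, and near $\pi$ on the other.

When $\sigma\in[\sigma^-,\sigma^+]$, the regularized solution follows a collinear one. Let $t_*$ be the critical point of $|\xi|$ that continues its $k$-th apsis. Then $\dot R(t_*)$, where $R=|\eta|$, is continuous and has opposite signs at $\sigma=\sigma^\pm$. Its zero set therefore separates the sides $\gamma=\gamma_\pm$. By the usual separation lemma for a rectangle, that set contains a continuum $Z$ joining $\varepsilon_0=\varepsilon_1$ to $\varepsilon_0=\varepsilon_2$.

*Step 2: aligning the binary.* Since $\gamma>0$, the pair $(z,z')$ never vanishes. Let $\Theta$ be the argument of $z'+iz$, continued from $\Theta=0$ at $\tau=0$. By (6) and (7), in $\mathcal B$ we have
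$$\Theta'=\cos^2\Theta+\tfrac\nu2\sin\Theta\cos\Theta+P\sin^2\Theta\ge c>0 .$$
On $Z$, the value of $\varepsilon$ at the exit is bounded below. So the $\tau$-time spent in $\mathcal B$ tends to infinity as $\varepsilon_0\to0$. The exit value of $\Theta$ is continuous, and it is bounded on the side $\varepsilon_0=\varepsilon_1$. For small $\varepsilon_2$, its range on $Z$ is therefore arbitrarily long.

The collinear solutions form an invariant set. So the transverse coordinates obey a linear system whose coefficients are close to those of the variational equation along the solution $\sigma_k$. In particular, $(\Gamma,G)$ at $t_*$ is obtained from $(z,z')$ at the exit by a matrix close to a fixed invertible one. The argument of $\Gamma+iG$ thus has a continuous determination on $Z$, which differs from $\pm\Theta$ by a bounded amount. Hence there is a point of $Z$ at which
$$\dot R(t_*)=0,\qquad G(t_*)=0,$$
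and at which $\Gamma(t_*)$ is nonzero, with whichever sign we prescribe.

*Step 3: no collision.* After normalization, the transverse coordinates of this solution are uniformly close to the variation in Lemma 7. So $\Gamma$ keeps a strict sign from before the first close approach of the binary until $t_*$. Since $\Gamma=0$ at a collision of the binary, the solution is collisionless on $[0,t_*]$.

*Step 4: periodicity.* At $t_*$ the Laplace vector is nonzero. It is parallel to $\xi$, because $t_*$ is an apsis, and to $\eta$, because $G=0$. So the bodies lie on a line. Since $|\xi|$ and $|\eta|$ are stationary, all velocities are perpendicular to this line. Let $\mathcal R$ be the reflection in it. By uniqueness of solutions, and by (2),
$$q(2t_*-t)=\mathcal Rq(t),\qquad (q_1,q_2,q_3)(-t)=-(q_2,q_1,q_3)(t).\tag{14}$$
Hence the shift by $2t_*$ acts as an involution. The solution is collisionless and has period $T=4t_*$ in the inertial frame.

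*Step 5: the word.* On $(0,t_*]$ the shape first crosses arc 2 southwards, and it never meets arc 3. The complement of the closed arc 3 and of $\mathbf c_3$ is an annulus. The homotopy class of the path after the first syzygy is therefore determined by its change of polar angle about $\mathbf c_3$. This polar angle is $\alpha$, up to sign and an additive constant.

Up to a small error, the passage from the first syzygy to $\mathcal B$ contributes a fixed multiple of $\pi$. From there to $t_*$ the contribution is $(k-1)\pi$, in the direction given by $\Gamma$. Indeed, each close approach adds $2\pi$, and if $k$ is even only half of the last one is completed.

Choose the sign of $\Gamma$ so that this direction agrees with that of the first crossing. The total change is then $m\pi$, where $m-k$ is a fixed integer. By the first identity in (14), the interval $[0,2t_*]$ has the word $(bA)^mb$. By the second, $[-2t_*,0]$ has the word $(aB)^ma$. The whole word is $w_m$, and every large $m$ occurs.

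The cyclic word $w_m$ contains $ab$ exactly once. So it is not a proper power, and $4t_*$ is the least period. Its reduced syzygy sequence has length $4m+4$, which distinguishes the families even after relabelling.

Finally, $\min_t r|E|$ is invariant under the equivalences in the theorem. It is positive for each orbit and at most $\varepsilon_1$. Since $\varepsilon_1$ can be taken arbitrarily small, each family contains infinitely many distinct orbits. ∎

Li and Liao [4] found $T^*/L_f\approx2.433\pm0.075$ for their 695 families, where $T^*=T|E|^{3/2}$. They suggested that this holds throughout the class (2).

**Theorem 2.** *The orbits of Theorem 1 can be chosen so that $T^*/L_f\to\pi/4$ as $m\to\infty$. The problem (1)–(2) has a second infinite sequence of families of collisionless periodic orbits, along which $T^*/L_f\to\pi/2$.*

*Proof.* Scale to $E=-1$, so that $r=\varepsilon$. The time taken to leave $\mathcal B$ is $\int\varepsilon^{3/2}d\tau$. It is bounded independently of $k$, because $\varepsilon$ grows exponentially in $\mathcal B$. For each $k$, the rest of the quarter orbit can be taken as close to the solution $\sigma_k$ as we wish. So $t_*=t_k+O(1)$, and Lemma 7 gives
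$$T^*=4t_*=\pi k\,(1+o(1)).$$
In Theorem 1, $L_f=4m+2=4k+O(1)$. This gives the first limit.

For the second, use the other side of $\sigma_H$. The binary now contains body 3, and Steps 1–4 are unchanged. In one half period the shape makes $k-1$ turns about one of $\mathbf c_1,\mathbf c_2$. In the other half it makes $k-1$ turns about the other point. The remaining pieces follow $S_{\gamma_*}$ and its symmetric images.

The cyclic word therefore consists of a run $a^{\pm(k-1)}$ and a run $b^{\pm(k-1)}$, separated by words of bounded length. For large $k$ it is not a proper power, and $L_f=2k+O(1)$. Hence infinitely many families occur, and $T^*/L_f\to\pi/2$. ∎

## IV. Concluding remarks

In this paper we proved that three equal masses with zero angular momentum and isosceles collinear initial conditions have infinitely many families of collisionless periodic orbits. The explicit families $w_m$ each contain infinitely many orbits. The ratio $T^*/L_f$ has the two limit values $\pi/4$ and $\pi/2$ in this class, so the quasi Kepler's third law cannot be restored by changing its constant.

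In the normalization (2), our initial velocities accumulate at a point of the zero-energy circle $v_1^2+v_2^2=5/6$, and the periods $T$ tend to infinity. This agrees with the observation in [6]. It also shows why a search restricted to $T\le200$, as in [4], does not see the limiting behaviour.

The proof gives no numerical value for $m_0$ or $\gamma_*$, and it says nothing about stability. It also does not decide whether every free homotopy class is realized for equal masses at zero angular momentum.
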